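\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\Rm}{R^{(\mu)}}
\newcommand{\rmu}{r^{(\mu)}}
\newcommand{\mmu}{m^{(\mu)}}
\newcommand{\lm}{\lambda_-}
\newcommand{\lp}{\lambda_+}

\begin{document}

\title{\Large Local Eigenvalue Density and Bulk Universality\\ for MANOVA Matrices with Finite Variance}
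\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the eigenvalues of the $n\times n$ matrix
$$(XX^*+YY^*)^{-1/2}\,YY^*\,(XX^*+YY^*)^{-1/2}$$
when the entries of $X$ and $Y$ are independent and standardized and their squares are uniformly integrable. This covers identically distributed entries with nothing more than a finite variance. In the bulk, at any distance $0<\eta\le1$ from the real axis, the Stieltjes transform is within $O(1/(n\eta)+\omega(n))$ of its limit. The estimate has exponential tails and no logarithmic factors. The quantity $\omega(n)\to0$ measures the tails of the entries and is $O(1/n)$ under a fourth moment bound. Hence the eigenvalue density converges on every scale much larger than $1/n$. Using a criterion of Bourgade and Huang, we deduce that the local statistics at each fixed bulk energy are those of the sine process.
\end{abstract}

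{\bf AMS Subject Classification:} 60B20, 15B52, 62H10

\medskip

{\bf Keywords:} MANOVA matrix, Jacobi ensemble, local law, finite variance, bulk universality.

\section{Introduction}

Alongside the Hermite and Laguerre ensembles, classical random matrix theory has a third family, the Jacobi ensemble, which arises when two sample covariance matrices are compared. Fix $a,b>1$, and let $Y$ and $X$ be independent random matrices of sizes $n\times[an]$ and $n\times[bn]$, respectively. Multivariate analysis of variance is based on the eigenvalues $\lambda_1,\dots,\lambda_n\in[0,1]$ of
\begin{equation}\label{defM}
M=(XX^*+YY^*)^{-1/2}\,YY^*\,(XX^*+YY^*)^{-1/2}.
\end{equation}
(If $XX^*+YY^*$ is singular, we use its pseudoinverse.) For Gaussian entries these eigenvalues form the Jacobi ensemble, and Wachter \cite{Wac80} found their limiting density
\begin{equation}\label{fM}
f_M(x)=(a+b)\frac{\sqrt{[(x-\lm)(\lp-x)]_+}}{2\pi x(1-x)},\qquad
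\lambda_\pm=\frac{\big(\sqrt{a(a+b-1)}\pm\sqrt b\,\big)^2}{(a+b)^2}\in(0,1).
\end{equation}
For other independent entries of mean zero and variance one, $M$ is called a \emph{general MANOVA matrix}.

A local law asserts that $f_M$ still describes the spectrum in windows whose length $\eta$ tends to zero. Erd\H{o}s and Farrell \cite{EF13} proved the first such result for general MANOVA matrices. They assumed subexponential entries. With $\varphi=(\log n)^{C\log\log n}$, they bounded the error in the Stieltjes transform by $\varphi/\sqrt{n\eta\kappa}$ for $\eta\ge\varphi^2/(n\kappa^2)$, where $\kappa$ measures the distance to $\lambda_\pm$. After conditioning on $Y$, the problem concerns a sample covariance matrix with a general population. For these matrices Knowles and Yin \cite{KY17} obtained the error $n^{\epsilon}/(n\eta)$ for $\eta\ge n^{-1+\epsilon}$; see \cite{FMPW26,MM26} for recent extensions. Local laws of this kind underlie the Tracy--Widom limits for $F$-matrices and canonical correlations \cite{HPZ16,HPY18,Yan20}. They lose a factor $n^\epsilon$, and they rest on higher moment or concentration assumptions.

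Both limitations have been studied for simpler ensembles. Logarithmic factors were removed for light-tailed Wigner matrices by Cacciapuoti, Maltsev and Schlein \cite{CMS15}, and for square sample covariance matrices with truncated entries and four moments in \cite{KM22}. G\"otze, Naumov and Tikhomirov \cite{GNT19} proved the local semicircle law under four moments. Aggarwal \cite{Agg19} proved a local semicircle law with logarithmic losses, and bulk universality, under $2+\epsilon$ moments. He remarked that universality is plausible for a fixed entry law with only a finite variance. Johansson \cite{Joh12} had treated that case for complex Wigner matrices with a Gaussian component of order one.

In this paper we remove both limitations at once for the matrix \eqref{defM}. We need no moment beyond the second, and our estimate holds on all scales with no logarithmic loss. Under four moments the error in the bulk is $O(1/(n\eta))$, the size of the fluctuations in the Gaussian case. We are not aware of an earlier local law on the microscopic scale under finite variance alone, even for Wigner or sample covariance matrices.

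The local law in \cite{EF13} was proposed as a step towards universality of the local statistics. We prove this universality in the bulk, again under finite variance. For this we use the recent theorem of Bourgade and Huang \cite{BH26} that loop equations characterize the sine process. Guionnet, Huang and Wang \cite{GHW26} have applied it to polynomials of Wigner matrices with all moments finite. In our setting the error in the loop equations may decay arbitrarily slowly, so it is essential that the local law lose no growing factor.

\section{Statement of the Main Results}

Let $\omega:[1,\infty)\to(0,\infty)$ be nonincreasing, with $\omega(L)\to0$ as $L\to\infty$. We call a real or complex random variable $x$ \emph{$\omega$-regular} if
\begin{equation}\label{regular}
\E x=0,\qquad \E|x|^2=1,\qquad \E\big[|x|^2\min(1,|x|^2/L)\big]\le\omega(L)\quad\text{for all }L\ge1 .
\end{equation}
A family of standardized variables is $\omega$-regular for some common $\omega$ exactly when the variables $|x|^2$ are uniformly integrable. In particular, any single law with mean zero and variance one qualifies. If $\E|x|^{2+\epsilon}\le A$ with $0<\epsilon\le2$, one may take $\omega(L)=AL^{-\epsilon/2}$.

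For $z=E+i\eta$ we compare the Stieltjes transforms
$$
m_n(z)=\frac1n\sum_{k=1}^n\frac1{\lambda_k-z},\qquad m_M(z)=\int\frac{f_M(x)}{x-z}\,dx .
$$
As we check in Appendix \ref{app}, $m_M$ is a root of the quadratic equation
\begin{equation}\label{quad}
v\,m^2-\ell\, m+\alpha=0,
\end{equation}
where
$$
v=z(1-z),\qquad \ell=(a-1)(1-z)-(b-1)z,\qquad \alpha=a+b-1 .
$$

\begin{definition}
Let $\D=\{E+i\eta:\ \lm\le E\le\lp,\ 0<\eta\le1\}$. For $z\in\D$ put
$$\kappa(E)=(\lp-E)(E-\lm),\qquad \sigma=\sqrt{\kappa(E)+\eta}.$$
\end{definition}

In the bulk $\sigma$ is of order one.

\begin{theorem}\label{main}
Fix $a,b>1$, and let the entries of $X$ and $Y$ be independent and $\omega$-regular. There are $C,c>0$, depending only on $a,b,\omega$, such that the following hold for all $n$ and all $t\ge0$.

\noindent $i)$ If $z\in\D$ and $\sigma^5\ge C\omega(n)$, then
\begin{equation}\label{mainm}
\P\left(|m_n(z)-m_M(z)|>\frac{t}{n\eta}+\frac{C}{n\eta\sigma}+\frac{C\omega(n)}{\sigma^4}\right)\le Ce^{-ct}.
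\end{equation}

\noindent $ii)$ Let $I\subset[\lm,\lp]$ be an interval, let $\N(I)$ be the number of eigenvalues of $M$ in $I$, and put $\kappa=\inf_{E\in I}\kappa(E)$. If $\kappa^{5/2}\ge C\omega(n)$, then
\begin{equation}\label{mainN}
\P\left(\Big|\N(I)-n\int_If_M\Big|>\Big(t+\frac C{\sqrt\kappa}\Big)\log(2+n|I|)+\frac{C\omega(n)}{\kappa^2}\,n|I|\right)\le Ce^{-ct}.
\end{equation}
\end{theorem}

The laws of the entries may differ from each other and may depend on $n$.

\begin{theorem}\label{univ}
Under the assumptions of Theorem \ref{main}, suppose that all entries are real $(\beta=1)$, or that all entries satisfy $\E x^2=0$ $(\beta=2)$. For every fixed $E\in(\lm,\lp)$, the point process
$$\sum_{k=1}^n\delta_{\pi nf_M(E)(\lambda_k-E)}$$
converges in distribution, in the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$. Its correlation measures of every order converge vaguely as well.
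\end{theorem}

By part $ii)$ of Theorem \ref{main}, $\N(I)/(n\int_If_M)\to1$ in probability for intervals at a fixed distance from the edges, as soon as $n|I|\to\infty$, however slowly.

Part $i)$ contains the Stieltjes transform estimate of \cite{EF13} on $\D$. Indeed, $m_n$ and $m_M$ are $n^2$-Lipschitz for $\eta\ge1/n$. By a union bound over a net, and after adjusting the constants, the estimate in $i)$ holds simultaneously for all allowed $z$ with $\eta\ge 1/n$, outside an event of probability $Cn^Ce^{-ct}$. Now assume bounded fourth moments and take $t=(\log n)^2$. In the range $n\eta\kappa^2\ge\varphi^2$ of \cite{EF13} we have $n\sigma^5\ge n\eta\kappa^{3/2}\to\infty$, so $i)$ applies and gives the error
$$
\frac{(\log n)^2+C\kappa^{-1}}{n\eta}\qquad\text{in place of}\qquad\frac{(\log n)^{C\log\log n}}{\sqrt{n\eta\kappa}} .
$$
We have not optimized the powers of $\sigma$. At the edge itself, the results quoted in the introduction are more precise for light-tailed entries.

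Uniform integrability cannot be replaced by the Lindeberg condition. Take $a=b=2$ and $k=\log\log n$, and let each entry be $\pm\sqrt{n/k}$ with probability $k/(2n)$ each, and zero otherwise. The entries are $o(\sqrt n)$, so the Lindeberg condition holds. With probability $(4+o(1))k^2e^{-6k}$, a given row has exactly one nonzero entry in $X$ and one in $Y$, each alone in its column. Every such row contributes the eigenvalue $1/2$. The expected multiplicity of this bulk point is therefore at least $n/(\log n)^6$ for large $n$, whereas \eqref{mainN} would make it bounded.

\subsection{General Approach}

Instead of conditioning on $Y$ as in \cite{EF13}, we treat $X$ and $Y$ together through the pencil $YY^*-z(XX^*+YY^*)$. Removing one column at a time, as in \cite{SB95}, leads to two polynomial equations for $m_n$ and for the trace of the inverse pencil. The large entries cannot simply be discarded, because the rank of that perturbation may be much larger than $n\eta$. We keep them, and proceed in three steps.

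First, a positive quadratic form is exponentially unlikely to be \emph{small}, however heavy the tails are. This bounds the diagonal resolvent entries from above. Lower bounds on such forms were used in this way for light tails in \cite{ESY10,EF13}, and we pass between scales by monotonicity as in \cite{CMS15}.

Second, we test the two equations against an exponential weight that changes little when one column is resampled. This requires only a truncated second moment of each quadratic form, and yet it gives exponential concentration. The device is related to Stein's method as used in \cite{Cha07,GNT19}. The first two steps feed into each other along dyadic values of $\eta$.

Third, the resulting moment bounds at $\eta\sim1/n$ allow us to make a single column Gaussian at a cost $o(1)$. Integration by parts in that column gives the loop equations. The theorem of \cite{BH26} is used only for Theorem \ref{univ}.

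\subsection{Conventions}

Constants $C,c>0$ depend only on $a,b,\omega$ unless we say otherwise, and unnumbered ones may vary between occurrences. We write $A\asymp B$ if $cB\le A\le CB$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_{HS}$, and $\Im A=(A-A^*)/2i$. From now on $m=m_n$.

If $h$ is the Stieltjes transform of a finite positive measure, then $|\partial_zh|\le\Im h/\eta$. Integrating in $\eta$ shows that, for $h\ne0$ and $u\ge1$,
\begin{equation}\label{mono}
\frac1u\le\frac{|h(E+i\eta)|}{|h(E+iu\eta)|}\le u,\qquad
\frac1u\le\frac{\Im h(E+i\eta)}{\Im h(E+iu\eta)}\le u .
\end{equation}

\section{A Matrix Pencil}

Let $N=[an]+[bn]$, and let $W=n^{-1/2}(Y,X)$ have columns $w_1,\dots,w_N$. Let $P$ be the diagonal $N\times N$ projection onto the first $[an]$ coordinates, and put
$$
D=P-z=\operatorname{diag}(d_1,\dots,d_N),\qquad S=WW^* .
$$
Thus $d_\mu\in\{1-z,-z\}$, and $|d_\mu|\asymp1$ on $\D$. Let $\Xi$ be the event $\{S\ge c_0\}$, where $c_0>0$ is the constant of Proposition \ref{events} below. On $\Xi$ we define
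$$
R=(WDW^*)^{-1}=S^{-1/2}(M-z)^{-1}S^{-1/2},
$$
and off $\Xi$ we set $R=0$. Finally, let
$$
r=\frac1n\tr R,\qquad r_M=\frac{m_M}{\alpha},\qquad \Lambda=|m-m_M|+|r-r_M| .
$$
This section is devoted to the following joint estimate.

\begin{theorem}\label{pencil}
Under the assumptions of Theorem \ref{main}, if $z\in\D$, $\sigma^5\ge C\omega(n)$ and $t\ge0$, then
$$
\P\left(\Lambda>\frac{t}{n\eta}+\frac{C}{n\eta\sigma}+\frac{C\omega(n)}{\sigma^4}\right)\le Ce^{-ct}.
$$
\end{theorem}

\subsection{Stieltjes Transforms of the Pencil}\label{identities}

For each vector $u$, the function $u^*Ru$ is the Stieltjes transform of a positive measure. We have $\Im R=\eta R^*SR=\eta RSR^*$ and $\partial_zR=RSR$. Moreover $R$, $RS^{1/2}$ and $S^{1/2}R$ have norm at most $C/\eta$. Therefore
\begin{equation}\label{ward}
\eta\big(\|Ru\|^2+\|R^*u\|^2+|u^*(\partial_zR)u|\big)+\eta^3\big(\|(\partial_zR)u\|^2+\|(\partial_zR)^*u\|^2\big)\le C\,\Im u^*Ru .
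\end{equation}
Define
$$
g_\mu=w_\mu^*Rw_\mu,\qquad \xi_\mu=g_\mu(1+d_\mu r)-r .
$$
Since $w_\mu^*S^{-1}w_\mu\le1$ on $\Xi$, we always have $|g_\mu|\le1/\eta$. On $\Xi$ we have $\sum_\mu g_\mu=nm$ and $\sum_\mu d_\mu g_\mu=n$. Together with $d_\mu^2=(1-2z)d_\mu+v$, this gives
\begin{equation}\label{sumxi}
\frac1n\sum_\mu\xi_\mu=F_0+O(|r|/n),\qquad \frac1n\sum_\mu d_\mu\xi_\mu=F_1+O(|r|/n)\qquad\text{on }\Xi,
\end{equation}
where
\begin{equation}\label{defF}
F_0=m-\alpha r,\qquad F_1=1+r(vm-\ell).
\end{equation}
The error terms in \eqref{sumxi} come from the integer parts $[an]$ and $[bn]$.

A superscript $(\mu)$ indicates that column $\mu$ has been deleted from $W$. We put $\Xi_\mu=\{S^{(\mu)}\ge c_0\}\subset\Xi$, and $\Rm=0$ off $\Xi_\mu$. Fix $\mu$, write $w=w_\mu$ and $d=d_\mu$, and let
$$
q=w^*\Rm w,\qquad \tau=(d^{-1}+q)^{-1}.
$$
On $\Xi_\mu$ the Sherman--Morrison formula reads $R=\Rm-\tau\Rm ww^*\Rm$. It yields
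\begin{equation}\label{column}
Rw=\frac\tau d\Rm w,\qquad w^*R=\frac\tau d\,w^*\Rm,\qquad \tau=d-d^2g_\mu,\qquad \xi_\mu=\frac\tau d\,(q-r).
\end{equation}
Also $m=-n^{-1}\partial_z\log\det(WDW^*)$, and restoring column $\mu$ multiplies the determinant by $d(d^{-1}+q)$. Hence, on $\Xi_\mu$,
\begin{equation}\label{increment}
r=\rmu-\frac\tau n\,w^*(\Rm)^2w,\qquad m=\mmu+\frac1{nd}-\frac\tau n\,(d^{-2}+\partial_zq).
\end{equation}
Since $|\tau|\le1/\Im(d^{-1}+q)$, inequality \eqref{ward} for $\Rm$ gives
\begin{equation}\label{rankone}
|r-\rmu|+|m-\mmu|\le\frac C{n\eta}\qquad\text{on }\Xi_\mu .
\end{equation}

\subsection{Large Deviation Estimates}

\begin{proposition}\label{events}
There is $c_0>0$ such that, with probability at least $1-Ce^{-cn}$, we have $S^{(\mu)}\ge c_0$ for all $\mu$ and $n^{-1}\tr S^{-1}\ge c_0$.
\end{proposition}

We begin with three facts about quadratic forms. The third is a small ball estimate of the type studied in \cite{RV15}. Let $\psi(u)=\min(u,u^2)$, and note that $\psi(u+u')\le4\psi(u)+4\psi(u')$ for $u,u'\ge0$.

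\begin{lemma}\label{forms}
Let $x$ be a vector with independent $\omega$-regular entries, and let $L\ge1$.
\begin{enumerate}
\item For every complex matrix $A$,
\begin{equation}\label{psibound}
\E\,\psi(|x^*Ax-\tr A|)\le C\sum_{i\ne j}|A_{ij}|^2+C\omega(L)\sum_i\big(|A_{ii}|+L|A_{ii}|^2\big).
\end{equation}
\item If $B\ge0$ and $\tr B\le1$, then $\E[x^*Bx\,\one(x^*Bx>2L)]\le C(L^{-1}+\omega(L))$.
\item If $0\le B\le1$, then $\P(x^*Bx\le\frac1{16}\tr B)\le Ce^{-c\tr B}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1.) The off-diagonal part of $x^*Ax$ has second moment at most $2\sum_{i\neq j}|A_{ij}|^2$. For the diagonal part put $y_i=A_{ii}|x_i|^2$, split $y_i$ according to whether $|y_i|\le1$, and center both pieces. We estimate the sum of the small pieces in $L^2$ and the sum of the large ones in $L^1$. This gives the bound $C\sum_i\E\psi(|y_i|)$, and
$$
\psi(|y_i|)\le|A_{ii}|(1+L|A_{ii}|)\,|x_i|^2\min(1,|x_i|^2/L).
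$$

2.) Apply \eqref{psibound} to $A=B/L$. Its right side is at most $C(L^{-2}+\omega(L)/L)$. On the event $x^*Bx>2L$ we have $\psi(|x^*Ax-\tr A|)\ge x^*Bx/(2L)$.

3.) We may assume that $T=\tr B$ is large. Let $y$ be the difference of two independent copies of $x$. By uniform integrability there is a constant $L_0$ with $\E[|y_i|^2\one(|y_i|\le L_0)]\ge1$ for all $i$. Since $\sum_iB_{ii}^2\le T$, Hoeffding's inequality shows that
\begin{equation}\label{hoeff}
\sum_iB_{ii}|y_i|^2\one(|y_i|\le L_0)\ge T/2
\end{equation}
with probability at least $1-e^{-cT}$. The vector $y$ has the law of $(\epsilon_iy_i)_i$, where the $\epsilon_i$ are independent uniform signs. Condition on a $y$ satisfying \eqref{hoeff} and on the signs with $|y_i|>L_0$. Then $h=\|B^{1/2}(\epsilon_iy_i)_i\|$ is a convex $L_0$-Lipschitz function of the remaining signs, and $\E h^2\ge T/2$. Talagrand's inequality \cite{Tal95} states that such a function deviates from its median by more than $u$ with probability at most $4\exp(-u^2/(16L_0^2))$. So the median is at least $\sqrt{T/2}-CL_0$, and $\P(h\le\sqrt T/2)\le4e^{-cT}$. Finally,
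$$
\P(x^*Bx\le T/16)^2\le\P\big(\|B^{1/2}y\|\le\sqrt T/2\big)\le5e^{-cT}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{events}]
We use the barrier method of \cite{BSS12}, which was adapted to random vectors in \cite{SV13,CT18}. Fix $\mu$, let $x_1,\dots,x_{N-1}$ be the columns of $\sqrt n\,W^{(\mu)}$, and put $A_k=\sum_{j\le k}x_jx_j^*$. We choose a small $\epsilon$, then a large $L$, and then a large $H\ge L/\epsilon$. Starting from $l_0=-n$, we construct numbers $l_k<\lambda_{\min}(A_k)$ such that the potential $\tr(A_k-l_k)^{-1}$, which starts at $1$, never increases.

Given $l_k$, let $l=l_k-H$ if $\lambda_{\min}(A_k)-l_k<H$, and let $l=l_k$ otherwise. A shift by $H$ lowers the potential by at least $1/(2H)$, so there are at most $2H$ shifts in all. The matrix $G=(A_k-l)^{-1}$ satisfies $0<G\le1/H$ and $\tr G\le1$. With $x=x_{k+1}$, set
$$
l_{k+1}=l+\Delta,\qquad
\Delta=\frac{(1-\epsilon)^2}{2+\epsilon}\,\min\Big(\frac{x^*G^2x}{\tr G^2},\,L\Big)\,\one(x^*Gx\le1+\epsilon).
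$$
Since $\Delta\le\epsilon H$, the matrix $\widetilde G=(A_k-l_{k+1})^{-1}$ satisfies $G\le\widetilde G\le G/(1-\epsilon)$, and it commutes with $G$. Hence, as required,
$$
\tr(A_{k+1}-l_{k+1})^{-1}-\tr G=\Delta\tr G\widetilde G-\frac{x^*\widetilde G^2x}{1+x^*\widetilde Gx}
\le\frac{\Delta\tr G^2}{1-\epsilon}-\frac{(1-\epsilon)\,x^*G^2x}{1+x^*Gx}\le0 .
$$
Condition on $x_1,\dots,x_k$. By part 2 of Lemma \ref{forms}, the minimum in $\Delta$ has mean at least $1-\epsilon$ if $L$ is large. By part 1, with $H$ in place of $L$,
$$\P(x^*Gx>1+\epsilon)\le C\epsilon^{-2}(H^{-1}+\omega(H))\le\epsilon/L$$
if $H$ is large. So $\Delta\in[0,L]$ has conditional mean at least $\frac12-3\epsilon$. By Azuma's inequality,
$$
l_{N-1}\ge-n-2H^2+(\tfrac12-4\epsilon)(N-1)
$$
with probability at least $1-e^{-cn}$. As $a+b>2$, the right side is at least $c_0n$ for small $\epsilon$ and large $n$. A union bound over $\mu$ proves the first assertion.

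For the second, Jensen's inequality gives $\E\,n^{-1}\tr(S+1)^{-1}\ge(1+a+b)^{-1}$. Changing one column changes $\tr(S+1)^{-1}$ by at most $1$. The bounded differences inequality completes the proof, after decreasing $c_0$.
\end{proof}

\subsection{The Quadratic Equation}

\begin{lemma}\label{stability}
Uniformly for $z\in\D$,
\begin{equation}\label{limitbounds}
|m_M|\asymp1,\qquad \Im m_M\asymp\sigma,\qquad \min_\mu|d_\mu^{-1}+r_M|\ge c,
\end{equation}
and for every realization of $W$,
\begin{equation}\label{stab}
\Lambda\le C\sigma^{-1}(1+|m|)\,(|F_0|+|F_1|).
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{quad}, since $|v|\asymp1$ and $|\ell|\le C$. We have $f_M(x)\le C\sqrt{\kappa(E)+|x-E|}$ everywhere, and $f_M\ge c\sigma$ on an interval of length $c\eta$ within distance $\eta$ of $E$. Integrating against the Poisson kernel gives the second bound. The third follows from the first and from two rearrangements of \eqref{quad}:
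$$
(1+zm_M)\big(1+(1-z)r_M\big)=a\,r_M,\qquad \big((1-z)m_M-1\big)(1-zr_M)=b\,r_M .
$$

Let $\widetilde m$ be the other root of \eqref{quad}. The sum
$$m_M+\widetilde m=\frac\ell v=\frac{a-1}z-\frac{b-1}{1-z}$$
has negative imaginary part. Since $\Im m>0$, it follows that $|m-\widetilde m|\ge\Im m_M\ge c\sigma$. Now \eqref{stab} follows from
$$
v(m-m_M)(m-\widetilde m)=\alpha F_1+(vm-\ell)F_0,\qquad \alpha(r-r_M)=m-m_M-F_0 .\qedhere
$$
\end{proof}

\subsection{A Bound on the Error Terms}

We now fix $E\in[\lm,\lp]$ and regard all quantities as functions of $\eta\in(0,1]$. Put
$$
K=n\eta,\qquad J=n\eta\sigma,\qquad \Psi=\frac1K+\frac{\omega(n)}{\sigma^3}.
$$
Let $\Reg(\eta)$ be the event that every $\Xi_\mu$ holds and that, at $z=E+i\eta$,
$$
|m|,|r|\le C_1,\qquad \sigma/C_1\le\Im r\le C_1\sigma,\qquad \min_\mu|d_\mu^{-1}+r|\ge1/C_1 .
$$
We fix a small $\epsilon_0\in(0,1)$ and a large $C_1$ such that
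\begin{align}
\{\Lambda(\eta)\le\epsilon_0\sigma(\eta)\}\cap\textstyle\bigcap_\mu\Xi_\mu&\subset\Reg(\eta/2)&&\text{for }0<\eta\le1,\label{R1}\\
\P(\Reg(\eta)^c)&\le Ce^{-cn}&&\text{for }\tfrac12\le\eta\le1.\label{R2}
\end{align}
Here \eqref{R1} follows from \eqref{limitbounds} and from \eqref{mono}, applied to the Stieltjes transforms $m$, $r$ and $d_\mu^{-1}+r$. For \eqref{R2} we use Proposition \ref{events}: if $\eta\in[\frac12,1]$, then on $\Xi$ we have $|m|,|r|\le C$, $\Im r\ge\frac1{4n}\tr S^{-1}$ and $\Im d_\mu^{-1}\ge\frac14$.

We shall choose a small $\gamma>0$ and then a small $\delta\le\gamma/2$. The constants in the next two lemmas do not depend on these choices. We call $\eta$ \emph{admissible} if
\begin{equation}\label{adm}
\frac{\Psi}{\sigma^2}=\frac1{n\eta\sigma^2}+\frac{\omega(n)}{\sigma^5}\le\delta .
\end{equation}
If $\eta$ is admissible, then so is every point of $[\eta,1]$, and
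\begin{equation}\label{admcons}
K\ge1,\qquad K^{-1}\le2\delta\sigma,\qquad \sigma^{-1}\le J,\qquad \gamma^{-1}\le(2\delta)^{-1}\le J\le2n .
\end{equation}
Note also that $J(u\eta)\ge uJ(\eta)$ for $u\ge1$. Our induction hypothesis will be
\begin{equation}\label{hyp}
\P(\Reg(\eta')^c)\le e^{-\gamma J(\eta')}\qquad\text{for all }\eta'\in[\eta,1].
\end{equation}

\begin{lemma}\label{diagonal}
There is a constant $C_2$ with the following property. Let $\eta$ be admissible and assume \eqref{hyp}. If $h$ is any of the functions $g_\mu$ or $\Rm_{ii}$, then
\begin{equation}\label{tail}
\P(|h|>C_2u/\sigma)\le Ce^{-\gamma uJ}\qquad\text{for all }u\ge1.
\end{equation}
Consequently $\E[|h|^p\one(|h|>C_2/\sigma)]\le C(p)\sigma^{-p}e^{-\gamma J}$ for every $p\ge0$.
\end{lemma}

\begin{proof}
We first show that, for every admissible $\eta$,
\begin{equation}\label{onescale}
\P\big(\Reg(\eta)\cap\{|h|>C_2/\sigma\}\big)\le Ce^{-cJ}.
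\end{equation}
On $\Reg(\eta)$ we have $\Im m\ge c_0\Im r$. By \eqref{rankone} and \eqref{admcons}, both $\Im\rmu$ and $\Im\mmu$ are then at least $c\sigma$.

Let $h=g_\mu$. Condition on any $W^{(\mu)}$ with $\Im\rmu\ge c\sigma$. The matrix $B=c_0\eta\Im\Rm$ satisfies $0\le B\le1$ and $\tr B\ge cJ$. Part 3 of Lemma \ref{forms}, with $x=\sqrt n\,w_\mu$, gives $\Im q\ge c\sigma$ outside an event of probability $Ce^{-cJ}$. Then $|\tau|\le C/\sigma$, and \eqref{column} gives $|g_\mu|\le C/\sigma$.

Let $h=\Rm_{ii}$. In this paragraph $P$ and $D$ have their $\mu$th row and column deleted. Write the $i$th row of $W^{(\mu)}$ as $n^{-1/2}y^*$, and let $\widetilde W$ consist of the other rows. On $\Xi_\mu$ it has rank $n-1$. Let the columns of $V$ be an orthonormal basis of the range of $\widetilde W^*$, and put
$$
G=\widetilde W^*(\widetilde WD\widetilde W^*)^{-1}\widetilde W=V(V^*PV-z)^{-1}V^*,\qquad Q=1-GD .
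$$
Since $V^*DQ=0$, we have $DQ=Q^*DQ$. The Schur complement formula therefore gives $1/\Rm_{ii}=n^{-1}y^*Q^*DQy$. Taking imaginary parts,
\begin{equation}\label{schur}
|\Rm_{ii}|\le\frac n{\eta\|Qy\|^2}.
\end{equation}
We have $\|Q\|\le C/\eta$. Since $\tr GD=n-1$ and $N\ge2n$,
$$
\|Q\|_{HS}^2=N-1-2(n-1)+\|GD\|_{HS}^2\ge c\|G\|_{HS}^2=\frac c\eta\,\Im\tr G .
$$
The matrix $M^{(\mu)}$ is unitarily equivalent to the compression of $P$ to the range of $(W^{(\mu)})^*$, so its eigenvalues interlace those of $V^*PV$. Thus $|\tr G-n\mmu|\le C/\eta$, and on $\Reg(\eta)$ we get $\Im\tr G\ge cn\sigma$. This last inequality involves only $\widetilde W$, which is independent of $y$. Condition on any $\widetilde W$ of rank $n-1$ that satisfies it, and apply part 3 of Lemma \ref{forms} to $B=c\eta^2Q^*Q$. Outside an event of probability $Ce^{-cJ}$ we obtain $\eta^2\|Qy\|^2\ge cJ$. With \eqref{schur}, this proves \eqref{onescale}.

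If $u\eta\le1$, then $|h(\eta)|\le u|h(u\eta)|$ by \eqref{mono}. So \eqref{tail} follows from \eqref{onescale} and \eqref{hyp} at $u\eta$, provided $\gamma$ is small. If $u\eta>1$, then $|h|\le C/\eta\le Cu$ always, and the event in \eqref{tail} is empty for large $C_2$. The last assertion follows by integrating \eqref{tail}, since $\gamma J\ge1$.
\end{proof}

The next lemma is the central estimate. In it, functions on $\C^2$ are evaluated at the random point $(m,r)$.

\begin{lemma}\label{average}
Let $\eta$ be admissible and assume \eqref{hyp}. Let $U:\C^2\to[1,\infty)$ be bounded. Let $\phi:\C^2\to\C$ satisfy $|\phi|\le1$ and vanish unless both arguments have modulus at most $C_1+1$. Suppose that $\phi$ and $\log U$ are $C_3K$-Lipschitz. Then, with $C$ depending also on $C_3$,
\begin{equation}\label{avg}
|\E[F_j\,\phi\, U]|\le C\Psi\,\E U+C\sigma^{-1}e^{-\gamma J}\sup U,\qquad j=0,1 .
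\end{equation}
\end{lemma}

\begin{proof}
Off $\Xi$ we have $\xi_\mu=0$ and $|F_j\phi|\le C$, and $\P(\Xi^c)\le e^{-\gamma J}$. By \eqref{sumxi} it is therefore enough to bound $|\E[\xi_\mu\phi U]|$ by the right side of \eqref{avg}, for each $\mu$. Let $\E_\mu$ and $\P_\mu$ refer to integration over column $\mu$ alone, and put $\tau_0=(d^{-1}+\rmu)^{-1}$. The event
$$
\B=\Xi_\mu\cap\Big\{\Im\rmu\le2C_1\sigma,\quad|\tau_0|\le2C_1,\quad\frac1n\sum_i|\Rm_{ii}|^2\le\frac{C_2^2+1}{\sigma^2}\Big\}
$$
depends only on $W^{(\mu)}$. By \eqref{rankone} and \eqref{admcons}, all its conditions except the last hold on $\Reg(\eta)$. For the last we use Lemma \ref{diagonal} with $p=2$ and Markov's inequality. Thus $\P(\B^c)\le Ce^{-\gamma J}$.

\emph{Step 1: quadratic forms.} We work on $\B$. Let $x=\sqrt n\,w_\mu$ and
$$
A_1=\frac1n\Rm,\qquad A_2=\frac\eta n(\Rm)^2,\qquad A_3=\frac\eta n\,\partial_z\Rm .
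$$
Put $Z_k=x^*A_kx-\tr A_k$ and $Z=|Z_1|+|Z_2|+|Z_3|$. By \eqref{ward},
$$
\|A_k\|_{HS}^2\le\frac{C\sigma}K,\qquad|(A_k)_{ii}|\le\frac Cn|\Rm_{ii}|,\qquad|\tr A_2|+|\tr A_3|\le C .
$$
Hence \eqref{psibound} with $L=n$ gives
\begin{equation}\label{EZ}
\E_\mu\psi(Z)\le C\Big(\frac\sigma K+\frac{\omega(n)}{\sigma^2}\Big)=C\sigma\Psi .
\end{equation}
Since $\tau^{-1}=\tau_0^{-1}+Z_1$, we also have, with $c_1=1/(4C_1)$,
\begin{equation}\label{smallZ}
|\tau|\le4C_1\quad\text{and}\quad|\tau-\tau_0|\le CZ\qquad\text{if }Z\le c_1 .
\end{equation}

\emph{Step 2: dependence of the weight on the column.} The identities \eqref{increment} read
$$
r=\rmu-\frac\tau K\,x^*A_2x,\qquad m=\mmu+\frac1{nd}-\frac\tau K\,(\eta d^{-2}+x^*A_3x).
$$
Define $(m_0,r_0)$ by the same formulas, with $\tau_0$ in place of $\tau$ and $\tr A_k$ in place of $x^*A_kx$. This point does not depend on $x$. On $\B$ it lies within $C/K$ of $(\mmu,\rmu)$, and so does $(m,r)$. Combining this with \eqref{smallZ} gives
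$$|m-m_0|+|r-r_0|\le CK^{-1}\min(1,Z).$$
Let $\phi_0$ and $U_0$ be the values of $\phi$ and $U$ at $(m_0,r_0)$. By the Lipschitz assumptions,
\begin{equation}\label{weight}
U\asymp U_0,\qquad|\phi U-\phi_0U_0|\le CU_0\min(1,Z)\qquad\text{on }\B .
\end{equation}

\emph{Step 3: conclusion.} Put $\widehat\tau=\tau\one(|\tau|\le C_4/\sigma)$. By \eqref{column} and \eqref{smallZ} we can choose $C_4$ so that, on $\B$, the inequality $\widehat\tau\ne\tau$ forces both $|g_\mu|>C_2/\sigma$ and $Z>c_1$. By the definition of $\xi_\mu$ we have $|\xi_\mu\phi|\le C(1+|g_\mu|)$. Lemma \ref{diagonal} then shows that the events $\B^c$ and $\B\cap\{\widehat\tau\ne\tau\}$ contribute at most $C\sigma^{-1}e^{-\gamma J}\sup U$ to $\E[\xi_\mu\phi U]$. By \eqref{column}, what remains is
\begin{equation}\label{remains}
d^{-1}\,\E\big[\one_\B\,(Z_1+\rmu-r)\,\widehat\tau\,\phi U\big].
\end{equation}
By \eqref{smallZ} and \eqref{weight}, $|\widehat\tau\phi U-\tau_0\phi_0U_0|\le C\sigma^{-1}U_0\min(1,Z)$ on $\B$. Since $\E_\mu Z_1=0$, the estimate \eqref{EZ} gives
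$$
|\E_\mu[Z_1\widehat\tau\phi U]|\le C\sigma^{-1}U_0\,\E_\mu\psi(Z)\le C\Psi U_0 .
$$
Moreover $\E_\mu|\widehat\tau|\le4C_1+C_4\sigma^{-1}\P_\mu(Z>c_1)\le C(1+\Psi)\le C$. Hence, by \eqref{rankone},
$$
\E_\mu|(\rmu-r)\widehat\tau\phi U|\le CU_0/K\le C\Psi U_0 .
$$
So \eqref{remains} has modulus at most $C\Psi\,\E[\one_\B U_0]\le C\Psi\,\E U$.
\end{proof}

\subsection{Proof of Theorem \ref{pencil}}

We first close the induction over scales. Put $\overline\Lambda=\min(\Lambda,\epsilon_0\sigma)$ and $\theta=3\gamma/(4\epsilon_0)$.

\begin{lemma}\label{induction}
One can choose $\gamma$, $\delta$ and $C_5$, with $C_5\delta\le\epsilon_0/9$, so that every admissible $\eta$ satisfies \eqref{hyp} and
\begin{equation}\label{expmoment}
\E\exp\big(\theta K(\overline\Lambda-C_5\Psi/\sigma)\big)\le2,\qquad
\P(\Lambda\ge\epsilon_0\sigma)\le2e^{-2\gamma J/3}.
\end{equation}
\end{lemma}

\begin{proof}
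Fix $\gamma\le\epsilon_0$ so small that Lemma \ref{diagonal} applies and that the bounds $Ce^{-cn}$ in Proposition \ref{events} and \eqref{R2} are at most $Ce^{-2\gamma J}$. By \eqref{admcons}, we can then make $J$ as large as we wish by decreasing $\delta$.

We show first that \eqref{hyp} implies \eqref{expmoment}. Let $\chi:\C^2\to[0,1]$ be a Lipschitz cutoff that equals $1$ when $|m|,|r|\le C_1$ and vanishes unless $|m|,|r|\le C_1+1$. Regard $F_j$ and $\overline\Lambda$ as functions of $(m,r)\in\C^2$, and apply Lemma \ref{average} with
$$
U=e^{\theta K\overline\Lambda},\qquad\phi=\chi\,\frac{F_j^*}{|F_j|+K^{-1}},
$$
where $F_j^*$ is the complex conjugate of $F_j$. The Lipschitz conditions hold because $\theta\le1\le K$. We have $\sup U\le e^{3\gamma J/4}$ and $F_j\phi\ge\chi|F_j|-K^{-1}$. Therefore
$$
\E[\chi|F_j|U]\le C\Psi\,\E U+C\sigma^{-1}e^{-\gamma J/4}.
$$
Since $\chi=1$ on $\Reg(\eta)$, the stability estimate \eqref{stab} and \eqref{hyp} give
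$$
\E[\overline\Lambda\,U]\le C_5\frac\Psi\sigma\,\E U+C\sigma^{-2}e^{-\gamma J/4},
$$
with $C_5$ independent of $\delta$. Let $T=\theta K(\overline\Lambda-C_5\Psi/\sigma)$. Then $e^T$ equals $U$ times a deterministic factor that is at most one. Using \eqref{admcons}, we get for small $\delta$
$$
\E[Te^T]\le CK\sigma^{-2}e^{-\gamma J/4}\le CJ^4e^{-\gamma J/4}\le1 .
$$
The inequality $e^T\le1+Te^T$ now gives $\E e^T\le2$. If $C_5\delta\le\epsilon_0/9$, then $\Lambda\ge\epsilon_0\sigma$ implies $T\ge\frac89\theta\epsilon_0J=\frac23\gamma J$. This proves \eqref{expmoment}.

Next we prove \eqref{hyp} for admissible $\eta\ge2^{-k}$, by induction on $k$. The case $k=1$ follows from \eqref{R2}. If $\eta$ is admissible and satisfies \eqref{hyp}, then \eqref{R1}, \eqref{expmoment} and Proposition \ref{events} give
$$
\P(\Reg(\eta/2)^c)\le2e^{-2\gamma J(\eta)/3}+Ce^{-2\gamma J(\eta)}\le e^{-\gamma J(\eta)/2}\le e^{-\gamma J(\eta/2)} .
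$$
Every admissible point of $[2^{-k-1},2^{-k}]$ is half of an admissible point of $[2^{-k},1]$, so this completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pencil}]
The constants $\gamma$ and $\delta$ are now fixed. Assume that $\sigma^5\ge2\omega(n)/\delta$, and put $u=t+2/(\delta\sigma)$, where $\sigma=\sigma(\eta)$. By \eqref{adm}, every $\eta_1\in[\eta,1]$ with $J(\eta_1)\ge u$ is admissible. After rescaling $t$, it suffices to show that
\begin{equation}\label{goal}
\Lambda\le C\Psi/\sigma+Cu/K
\end{equation}
outside an event of probability $2e^{-ct}$. There are three cases.

Suppose that $u\le J(\eta)$. By \eqref{expmoment} and Markov's inequality, $\overline\Lambda\le C_5\Psi/\sigma+\epsilon_0t/(2K)$ outside an event of probability $2e^{-ct}$. The right side is at most $(\frac19+\frac12)\epsilon_0\sigma$, so in that case $\overline\Lambda=\Lambda$.

Suppose that $J(\eta)<u\le J(1)$. Choose $\eta_1>\eta$ with $J(\eta_1)=u$, and let $\sigma_1=\sigma(\eta_1)$. By \eqref{expmoment}, $\Lambda(\eta_1)\le\epsilon_0\sigma_1$ outside an event of probability $2e^{-2\gamma u/3}$. Then each $h\in\{m,r,m_M,r_M\}$ satisfies $\Im h(\eta_1)\le C\sigma_1$, and \eqref{mono} gives
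$$
|h(\eta)-h(\eta_1)|\le\int_\eta^{\eta_1}\frac{\Im h(y)}y\,dy\le\int_\eta^{\eta_1}\frac{C\eta_1\sigma_1}{y^2}\,dy\le\frac{Cu}K .
$$
Since also $\sigma_1\le u/K$, we obtain \eqref{goal}.

Finally, if $u>J(1)$, then $u>n$, and \eqref{goal} follows from the deterministic bound $\Lambda\le C/\eta$.
\end{proof}

\section{General MANOVA Matrices}

\begin{proof}[Proof of Theorem \ref{main}]
Part $i)$ is contained in Theorem \ref{pencil}. For part $ii)$ we use a contour argument that goes back to Pleijel \cite{Ple63}. Let $E_1\le E_2$ be the endpoints of $I$, and let $z_j=E_j+i/n$. Let $\Gamma$ be the path that rises from $z_1$ to height $\max(|I|,1/n)$, runs horizontally, and descends to $z_2$. For $\lambda\in\R$,
$$
\Im\int_\Gamma\frac{dz}{\lambda-z}=\arg(z_1-\lambda)-\arg(z_2-\lambda).
$$
With $u=n(\lambda-E_j)$ we have
$$
\arg(z_j-\lambda)=\frac\pi2+\arctan u=\pi\one(u>0)-\frac{u+O(1)}{1+u^2},\qquad\frac1{n(\lambda-z_j)}=\frac{u+i}{1+u^2}.
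$$
The value of the indicator at $u=0$ is immaterial. Hence every probability measure $\nu$, with Stieltjes transform $h$, satisfies
$$
\Big|\pi\nu(I)-\Im\int_\Gamma h(z)\,dz\Big|\le\frac Cn\big(|h(z_1)|+|h(z_2)|\big).
$$
We apply this to $m$ and to $m_M$. On $\Gamma$ we have $\sigma\ge\sqrt\kappa$, so part $i)$ gives
$$
|m(z)-m_M(z)|\le\frac{T_z+C\kappa^{-1/2}}{n\Im z}+\frac{C\omega(n)}{\kappa^2},
$$
with random variables $T_z\ge0$ such that $\E e^{cT_z}\le C$. Let $\rho$ be the measure $|dz|/\Im z$ on $\Gamma$, plus unit masses at $z_1$ and $z_2$. Its total mass satisfies $2\le|\rho|\le C\log(2+n|I|)$. The length of $\Gamma$ is at most $3|I|$, and both $|m_M|$ and $\omega(n)/\kappa^2$ are bounded. Therefore
$$
\Big|\N(I)-n\int_If_M\Big|\le C|\rho|\Big(\frac1{\sqrt\kappa}+\frac1{|\rho|}\int T_z\,d\rho\Big)+\frac{C\omega(n)}{\kappa^2}\,n|I| .
$$
By Jensen's inequality, $\E\exp(c|\rho|^{-1}\int T_z\,d\rho)\le C$. Markov's inequality gives \eqref{mainN}.
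\end{proof}

\section{Bulk Universality}

We use the following special case of \cite[Theorem 1.9]{BH26}. Put $\beta'=2/\beta-1$.

\begin{theorem}[Bourgade--Huang]\label{BH}
Let $\beta\in\{1,2\}$. For each $n$, let $y_1,\dots,y_n$ be random real numbers, let $b_n$ be a real constant, and put $s_n(\zeta)=b_n+\sum_k(y_k-\zeta)^{-1}$. Suppose that for every $p\ge1$, uniformly for $\zeta_1,\dots,\zeta_p$ in compact subsets of $\C\setminus\R$,
\begin{multline}\label{loop}
\E\Big[\big(s_n(\zeta_1)^2+1+\beta's_n'(\zeta_1)\big)\prod_{j=2}^ps_n(\zeta_j)\Big]\\
+\frac2\beta\sum_{j=2}^p\E\Big[\Big(\partial_{\zeta_j}\frac{s_n(\zeta_1)-s_n(\zeta_j)}{\zeta_1-\zeta_j}\Big)\prod_{l\ne1,j}s_n(\zeta_l)\Big]\longrightarrow0,
\end{multline}
where difference quotients are extended holomorphically to the diagonal. Then $\sum_k\delta_{y_k}$ converges in distribution, in the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$.
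\end{theorem}

Fix $E\in(\lm,\lp)$ and let $\varrho=\pi f_M(E)$. We call $z=E+\zeta/(n\varrho)$ \emph{microscopic} if $\zeta$ lies in a fixed compact subset of $\C\setminus\R$. In this section constants may also depend on $E$, on this set and on $p$. All $o(1)$ terms are uniform in the microscopic points and in $\mu$. The formulas of Section \ref{identities} extend to the lower half plane through $R(\bar z)=R(z)^*$.

At microscopic points, for every $k$ and all large $n$,
\begin{equation}\label{moments}
\E|m|^k+\E|r|^k+\E|g_\mu|^k+\E|\Rm_{ii}|^k\le C(k).
\end{equation}
For $m$ and $r$ this follows from Theorem \ref{pencil}. For the other two, note that $\eta=L/n$ is admissible for a large constant $L$ and all large $n$. Lemmas \ref{diagonal} and \ref{induction} give the bound there, and \eqref{mono} transfers it to every microscopic point.

\subsection{Replacing One Column}

The first lemma is a version of Rotar's invariance principle \cite{Rot79}.

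\begin{lemma}\label{invariance}
Fix $k$ and $L$. Let $x$ and $\widetilde x$ have independent $\omega$-regular entries, with $\E x_i^2=\E\widetilde x_i^2$. Let $A_1,\dots,A_k$ be matrices such that
\begin{equation}\label{influence}
|(A_l)_{ii}|+\|A_le_i\|^2+\|A_l^*e_i\|^2\le\rho_i\quad\text{for all }l,i,\qquad\sum_i\rho_i\le L .
\end{equation}
Let $\Phi:\C^k\to\C$ have real derivatives up to order three bounded by $L$. Then
$$
\E\,\Phi\big((x^*A_lx)_l\big)-\E\,\Phi\big((\widetilde x^*A_l\widetilde x)_l\big)\to0\qquad\text{as }\rho_*=\max_i\rho_i\to0,
$$
at a rate depending only on $k$, $L$ and $\omega$.
\end{lemma}

\begin{proof}
Apply \eqref{psibound} to the diagonal part of $A_l$, with $1/\rho_*$ in place of $L$. It shows that $\sum_i(A_l)_{ii}(|x_i|^2-1)\to0$ in $L^1$, and likewise for $\widetilde x$. We may thus replace the diagonal part of each form by $\tr A_l$.

Now exchange $x_i$ for $\widetilde x_i$, one index at a time. At step $i$, the $l$th form depends on $x_i$ through a term $\bar x_iu_l+x_iu_l'$, where $u_l$ and $u_l'$ involve only the other coordinates. By \eqref{influence}, $\sum_l(|u_l|^2+|u_l'|^2)=k\rho_iT_i$, where $T_i$ is a nonnegative Hermitian form of trace at most one in those coordinates. Expand $\Phi$ to second order in $x_i$ and $\bar x_i$. The Taylor polynomial has the same expectation for $x_i$ as for $\widetilde x_i$, and the remainder is at most
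$$
C\rho_i\,|x_i|^2T_i\,\min\big(1,(\rho_*|x_i|^2T_i)^{1/2}\big).
$$
The variables $T_i$ are uniformly integrable by part 2 of Lemma \ref{forms}. By independence, so are the products $|x_i|^2T_i$. Hence the expected remainder is $o(1)\rho_i$, uniformly in $i$, and the same holds for $\widetilde x_i$. Summing over $i$ proves the lemma.
\end{proof}

Let $z=z_1$ and $z_2,\dots,z_p$ be microscopic. Put $\Pi=\prod_{j=2}^pm(z_j)$, and let $\Pi_j$ be the same product without the factor $m(z_j)$. Define
\begin{align*}
h_\mu(z',z)&=\frac1n\,d_\mu(z')\,w_\mu^*R(z')R(z)w_\mu,\\
\Lo_\mu&=\big(\xi_\mu(z)+\beta'h_\mu(z,z)\big)\Pi+\frac2{\beta n}\sum_{j=2}^p\Pi_j\,\partial_{z_j}h_\mu(z_j,z).
\end{align*}

\begin{lemma}\label{onecolumn}
Under the assumptions of Theorem \ref{univ}, $\E\Lo_\mu=o(1)$.
\end{lemma}

\begin{proof}
We compare with the model in which $x=\sqrt n\,w_\mu$ is replaced by a standard real $(\beta=1)$ or complex $(\beta=2)$ Gaussian vector. After enlarging $\omega$, this model also satisfies our assumptions, so \eqref{moments} holds for both models. By \eqref{ward},
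$$|h_\mu(z',z)|+n^{-1}|\partial_{z'}h_\mu(z',z)|\le C\big(|g_\mu(z')|+|g_\mu(z)|\big)$$
at microscopic points. Hence, in both models,
\begin{equation}\label{L2}
\E|\Lo_\mu|^2\le C .
\end{equation}

\emph{The Gaussian model.} Condition on $W^{(\mu)}$ in $\Xi_\mu$. Then $R$ and $m$ are smooth bounded functions of $w=w_\mu$, with derivatives of polynomial growth. Let $\partial_i$ be the derivative in the $i$th coordinate of $w$, taken in the Wirtinger sense if $\beta=2$. We have $\partial_i(ww^*)=e_iw^*+\beta'we_i^*$, and $R$ is symmetric if $\beta=1$. Therefore
$$
\frac1n\sum_i\partial_i(Rw)_i=r(1-d_\mu g_\mu)-\beta'h_\mu(z,z),\qquad
\partial_im(z_j)=-\frac2{\beta n}\,\partial_{z_j}\big[d_\mu(z_j)\,(w^*R(z_j))_i\big],
$$
where the second formula comes from $m=-n^{-1}\partial_z\log\det(WDW^*)$. Gaussian integration by parts gives $\E_\mu[g_\mu\Pi]=n^{-1}\sum_i\E_\mu\partial_i[(Rw)_i\Pi]$. By the last display, this is the identity $\E_\mu\Lo_\mu=0$. The event $\Xi_\mu^c$ contributes $o(1)$ by \eqref{L2} and Proposition \ref{events}.

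\emph{The comparison.} By \eqref{column} and \eqref{increment}, on $\Xi_\mu$ the variable $\Lo_\mu$ is a polynomial, with bounded degree and coefficients, in the following quantities, where $1\le j\le p$:
\begin{enumerate}
\item[(a)] $\mmu(z_j)$ and $\rmu(z_j)$;
\item[(b)] $\tau(z_j)=(d_\mu(z_j)^{-1}+q(z_j))^{-1}$;
\item[(c)] the forms $x^*Ax$, where $A$ is one of the matrices $n^{-1}\Rm(z_j)$, $n^{-2}\partial_z\Rm(z_j)$, or a product of two of them.
\end{enumerate}
The $q(z_j)$ are among the forms (c). The matrices in (c) have bounded norm. By \eqref{ward} and the Cauchy--Schwarz inequality, they satisfy the first condition in \eqref{influence} with $\rho_i=Cn^{-1}\sum_j|\Rm_{ii}(z_j)|$. By \eqref{moments}, $\E[n\sum_i\rho_i^2]\le C$.

All the quantities (a)--(c), restricted to $\Xi_\mu$, have bounded first moments in both models. For (a) and (b) this follows from \eqref{rankone}, \eqref{column} and \eqref{moments}. For (c) it follows from $\E_\mu|x^*Ax|\le\sum_i|A_{ii}|+2\|A\|_{HS}$.

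Fix a large $L$. Let $\B_L$ be the event that $\Xi_\mu$ holds, that the quantities (a) have modulus at most $L$, and that $n\sum_i\rho_i^2\le L^2$. It depends only on $W^{(\mu)}$, and on it $\sum_i\rho_i\le L$ and $\rho_*\le L/\sqrt n$. Let $\chi_L$ be a product of smooth cutoffs, with values in $[0,1]$, that equals $1$ when all of (b) and (c) have modulus at most $L$ and vanishes when one of them exceeds $2L$. Then $\one_{\B_L}\chi_L=1$ outside an event of probability $C/L+o(1)$. By \eqref{L2}, in both models
$$
|\E\Lo_\mu-\E[\one_{\B_L}\chi_L\Lo_\mu]|\le CL^{-1/2}+o(1).
$$
Given $W^{(\mu)}$ in $\B_L$, the product $\chi_L\Lo_\mu$ is a smooth function of the forms (c), and its derivatives up to order three are bounded in terms of $L$. By Lemma \ref{invariance}, the values of $\E[\one_{\B_L}\chi_L\Lo_\mu]$ in the two models differ by $o(1)$. We let $n\to\infty$ and then $L\to\infty$.
\end{proof}

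\subsection{Proof of Theorem \ref{univ}}

Checking the two possible diagonal entries of $P$ shows that
$$(z-z')D(z)D(z')=v(z)D(z')-v(z')D(z).$$
Since $WD(z)W^*=R(z)^{-1}$ on $\Xi$, cyclicity of the trace gives
$$
\frac1n\sum_\mu h_\mu(z',z)=\frac{r(z)}n,\qquad
\frac1n\sum_\mu d_\mu(z)h_\mu(z',z)=\frac1n\,\frac{(vr)(z)-(vr)(z')}{z-z'} .
$$
We sum Lemma \ref{onecolumn} over $\mu$, first with weights $1/n$ and then with weights $d_\mu(z)/n$. Using \eqref{sumxi}, \eqref{moments} and $\P(\Xi^c)=o(1)$, we obtain
\begin{equation}\label{first}
\E\big[(m(z)-\alpha r(z))\,\Pi\big]=o(1)
\end{equation}
and
\begin{equation}\label{second}
\E\Big[\Big(1+r(vm-\ell)+\frac{\beta'}n\partial_z(vr)\Big)\Pi
+\frac2{\beta n^2}\sum_{j=2}^p\Pi_j\,\partial_{z_j}\frac{(vr)(z)-(vr)(z_j)}{z-z_j}\Big]=o(1).
\end{equation}

We use \eqref{first}, which holds for every $p$, to eliminate $r$ from \eqref{second}. For $h$ holomorphic off the real axis,
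$$
\frac1n\partial_zh(z)=\frac1{2\pi in}\oint\frac{h(z')\,dz'}{(z'-z)^2},\qquad
\frac1{n^2}\partial_{z_j}\frac{h(z)-h(z_j)}{z-z_j}=\frac1{2\pi in^2}\oint\frac{h(z')\,dz'}{(z'-z)(z'-z_j)^2}.
$$
Here the contour has one component in each half plane, has length $O(1/n)$, and stays at distance at least $c/n$ from $\R$ and from all the $z_j$. Both expressions are thus integrals of $h$ over microscopic points (for a larger compact set) against deterministic measures of bounded total variation. So \eqref{first} allows us to replace $r$ by $m/\alpha$ throughout \eqref{second}. By the same formulas and \eqref{moments}, we may also replace $v$ and $\ell$ by their values at $E$.

At the point $E$ the roots of \eqref{quad} are $m_E\pm i\varrho$, where $m_E=\ell(E)/(2v(E))$ is real. Multiplying by $\alpha/v(E)$, we arrive at
\begin{equation}\label{third}
\E\Big[\Big((m(z)-m_E)^2+\varrho^2+\frac{\beta'}n\partial_zm(z)\Big)\Pi
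+\frac2{\beta n^2}\sum_{j=2}^p\Pi_j\,\partial_{z_j}\frac{m(z)-m(z_j)}{z-z_j}\Big]=o(1).
\end{equation}
This also holds with any subset of the points $z_2,\dots,z_p$. Taking a linear combination over subsets, we may replace each factor $m(z_l)$ in $\Pi$ and $\Pi_j$ by $m(z_l)-m_E$. Now put
$$
s_n(\zeta)=\frac{m(E+\zeta/(n\varrho))-m_E}\varrho=-\frac{m_E}\varrho+\sum_{k=1}^n\frac1{n\varrho(\lambda_k-E)-\zeta}.
$$
After division by $\varrho^{p+1}$, the identity becomes \eqref{loop}. Theorem \ref{BH} gives the convergence in distribution.

Finally, let $\Phi$ be continuous and compactly supported on $\R^k$. The sum of $\Phi$ over $k$-tuples of rescaled eigenvalues with distinct indices is a vaguely continuous function of the configuration. It is bounded by $C\N(I)^k$ for an interval $I$ of length $O(1/n)$ around $E$, so it is uniformly integrable by \eqref{mainN}. Its expectation therefore converges, which is the assertion about correlation measures. \qed

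\appendix
\section{The Equation for $m_M$}\label{app}

From \eqref{fM} we get $(a+b)^2\lm\lp=(a-1)^2$ and $(a+b)^2(\lm+\lp)=2(a\alpha+b)$. Comparing coefficients gives
$$
\ell^2-4\alpha v=(a+b)^2(z-\lm)(z-\lp).
$$
Thus one root of \eqref{quad} is
$$
h(z)=\frac{\ell+(a+b)\sqrt{(z-\lm)(z-\lp)}}{2z(1-z)},
$$
where the square root is holomorphic off $[\lm,\lp]$ and behaves like $z$ at infinity. The second term in the numerator equals $-(a-1)$ at $z=0$ and $b-1$ at $z=1$, so both singularities are removable. Moreover $h(z)\sim-1/z$ at infinity, $h$ is bounded near $[\lm,\lp]$, and its jump across this interval is $2\pi if_M$. By Cauchy's formula, $h=m_M$.

\end{document}
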